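\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Gr}{Gr}

\title[Knaster's Problem for Linearly Independent Points]{Knaster's Problem for Linearly Independent Points via Fourier Analysis on Finite $p$-Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Knaster asked in 1947 whether a continuous map from a sphere to $\mathbb{R}^m$ must be constant on a rotated copy of a given finite set. This fails in the dimension he proposed. On spheres of large dimension it was known, for all $m$, for pairs, for non-equatorial triangles, and for subsets of certain symmetric configurations. We prove it for \textit{every} linearly independent set and every $m$. The main step is to show that every such set lies in an orbit of a finite $p$-group, for any prime $p$. This rests on the approximation of round spheres by $p$-group orbits, which answers a question of Bukh and Karasev and is impossible for abelian groups. A second argument shows that for each fixed set a sphere of dimension $O(m^2\log 2m)$ suffices.
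\end{abstract}

\maketitle

\section{Introduction}

\subsection{A History of Knaster's Problem}
Hopf \cite{Hopf} extended the Borsuk--Ulam theorem in 1944 by showing that a continuous map $S^m\rightarrow\mathbb{R}^m$ identifies two points at any prescribed distance. Three years later Knaster \cite{Knaster} asked for a version with more points. A \textit{copy} of a finite set $X$ of unit vectors will mean a set of unit vectors with the same Gram matrix.

\begin{problem}
Given a set $X$ of $k$ unit vectors and an integer $m\geq 1$, is there an $n$ such that every continuous map $f:S^{n-1}\rightarrow\mathbb{R}^m$ is constant on a copy of $X$?
\end{problem}

We write $n(X,m)$ for the least such $n$. Knaster proposed that $n=m+k-1$ always suffices. For $m=1$ this holds for orthonormal sets, by Yamabe and Yujob\^o \cite{YY}, and for all triples, by Floyd \cite{Floyd}. Counterexamples with $m\geq 2$ were found by Makeev, by Babenko and Bogaty\u{\i}, and by Chen (see \cite{BB, Chen}). Kashin and Szarek \cite{KS} gave the first with $m=1$, and Hinrichs and Richter \cite{HR} found more. Attention then turned to finiteness. The \textit{weak Knaster conjecture} (\cite[Conjecture 1.1]{BK}, \cite[Conjecture 2]{DK}) asks for a bound on $n(X,m)$ in terms of $k$ and $m$. Part of its motivation was Milman's observation \cite{Milman} that such bounds bear on Dvoretzky's theorem, for which Klartag and Moshe \cite{KM} have recently obtained a polynomial estimate.

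Even for a single set $X$, however, finiteness has been known only in special cases. It holds if $X$ lies in an orbit of a $p$-torus $\mathbb{Z}_p^a$ (see \cite{Volovikov} and \cite[Theorem 1.2]{BK}), or more generally of a finite $p$-group \cite{DK}. Bukh and Karasev \cite[Theorem 4.1]{BK} placed every linearly independent \textit{triple} in an orbit of a $p$-torus. They also treated simplices for maps defined on all of $\mathbb{R}^n$, where the radius of the orbit is free. On the unit sphere they found a barrier: no orbit of an abelian group comes close to all of a great $2$-sphere \cite[Theorem 2.2]{BK}. For large $k$, a non-empty open set of configurations therefore lies in no abelian orbit. Orbits of symmetric groups do approximate great spheres, by Matou\v{s}ek and R\"odl \cite{MR}, but these groups lack the necessary Borsuk--Ulam property. This led to the following question \cite[Problem 2.6]{BK}.

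\begin{problem}
Given $d$ and $\varepsilon>0$, is there an orthogonal action of a finite $p$-group on a unit sphere with an orbit whose $\varepsilon$-neighborhood contains a great $(d-1)$-sphere?
\end{problem}

\subsection{A Non-Abelian Fourier Perspective}
We answer Problem 2 affirmatively for every prime $p$, and Problem 1 affirmatively for every linearly independent $X$ and every $m$. The statements are given in Section 2.

Our topological step is phrased as in Simon's approach \cite{Simon} to the topological Tverberg problem. There the points of a configuration are indexed by a finite group, coincidences of their images are read as the vanishing of Fourier transforms, and this vanishing is forced by an Euler class. Points of disjoint faces can be indexed by any group of the right order. In Knaster's problem the configuration is rigid, so the group must be constructed from it, and by the barrier above it must in general be non-abelian. We do this in Section 3, again by Fourier analysis. If a distribution on $\mathbb{Z}_q$ has only the frequencies $0$ and $\pm1$, then an \textit{average} of nearby translates agrees with a \textit{single} translate up to second order. Iterating this fact along a wreath product of cyclic groups allows one orbit to imitate all unit linear combinations of $d$ almost orthogonal vectors.

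Section 4 contains the topology. The Euler class argument gives no explicit dimension, so we add there a separate argument which gives a bound polynomial in $m$. The limits of both methods are discussed in Section 4.3.

\section{Knaster Coincidences and $p$-Group Orbits}

For unit vectors $X=\{x_1,\ldots,x_k\}$, let $\lambda(X)$ be the least eigenvalue of the Gram matrix $(\langle x_i,x_j\rangle)$. Thus $X$ is linearly independent iff $\lambda(X)>0$. Our first theorem is the weak Knaster conjecture for all sets with $\lambda(X)$ bounded away from zero. The antipodes of the points can be included at no cost.

\begin{theorem}\label{knaster}
For all $k,m\geq 1$ and $\lambda>0$ there is an $n_0=n_0(k,\lambda,m)$ with the following property. Let $n\geq n_0$, and let $X=\{x_1,\ldots,x_k\}\subset S^{n-1}$ satisfy $\lambda(X)\geq\lambda$. Then for every continuous map $f:S^{n-1}\rightarrow\mathbb{R}^m$ there is a $\rho\in SO(n)$ such that
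\begin{equation}
f(\rho x_1)=\cdots=f(\rho x_k)=f(-\rho x_1)=\cdots=f(-\rho x_k).
\end{equation}
\end{theorem}

This will be deduced from the next theorem, whose first part solves Problem 2.

\begin{theorem}\label{orbits}
Let $p$ be any prime.

\noindent (a) For all $d\geq1$ and $\varepsilon>0$ there exist a finite $p$-group $G$, a finite-dimensional orthogonal representation $V$ of $G$, a unit vector $v\in V$, and a $d$-dimensional subspace $E\subset V$, such that every unit vector of $E$ is within $\varepsilon$ of the orbit $Gv$.

\noindent (b) For all $k\geq 1$ and $\lambda>0$ there exist a finite $p$-group and a finite-dimensional orthogonal representation of it in which every set $X$ of $k$ unit vectors with $\lambda(X)\geq\lambda$ has a copy contained in some orbit.
\end{theorem}

An injective map shows that $n(X,m)>m$ whenever $k\geq2$. For a fixed set we have the following upper bound.

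\begin{theorem}\label{bound}
For every linearly independent finite set $X$ of unit vectors there is a constant $C_X$ such that $n(X,m)\leq C_X\,m^2\log(2m)$ for all $m\geq 1$.
\end{theorem}

\subsection{A Geometric Interpretation}
Unit vectors are linearly independent iff they are the vertices of a non-degenerate simplex of circumradius less than $1$. Hence every such simplex can be inscribed in a fiber of any continuous map $S^{n-1}\rightarrow\mathbb{R}^m$, once $n$ is large. For example, let $K_1,\ldots,K_m\subset\mathbb{R}^n$ be convex bodies with the origin in their interiors. Theorem \ref{knaster}, applied to their radial functions, gives one rotation of the cross-polytope with vertices $\pm x_i$ which has a dilate inscribed in each $K_j$.

Linearly independent $k$-tuples form an open set of full measure when $n\geq k$. Moreover, an arbitrary $X$ may be replaced by the points $\sqrt{1-\varepsilon^2}\,x_i+\varepsilon e_i$, where the $e_i$ are orthonormal and orthogonal to $X$. These have least eigenvalue at least $\varepsilon^2$. So in a dimension depending only on $k$, $m$ and $\varepsilon$, every set of $k$ points has the Knaster property after a perturbation of size $O(\varepsilon)$ that does not depend on $f$.

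\section{A Fourier Approach on Finite $p$-Groups}

Let $G$ be a finite group with an orthogonal representation $V$, and fix a unit vector $v\in V$. A map $f=(f_1,\ldots,f_m):S^{n-1}\rightarrow\mathbb{R}^m$ and a linear isometric embedding $\iota:V\rightarrow\mathbb{R}^n$ give functions $F_j(g)=f_j(\iota(gv))$ on $G$. Their Fourier transforms at an irreducible unitary representation $\chi:G\rightarrow U(d_\chi)$ are the matrices
\begin{equation}\label{transform}
c_{j,\chi}(\iota)=\frac{1}{|G|}\sum_{g\in G}f_j(\iota(gv))\,\chi(g)^{-1}.
\end{equation}
The following is the analogue for orbits of \cite[Lemma 3.1]{Simon}.

\begin{lemma}\label{fourier}
The map $f$ is constant on $\iota(Gv)$ iff $c_{j,\chi}(\iota)=0$ for all $j$ and all non-trivial $\chi$.
\end{lemma}

\begin{proof}
If these transforms vanish, then the inversion formula
\[F_j(g)=\sum_\chi d_\chi\Trace(c_{j,\chi}(\iota)\chi(g))\]
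has only its constant term. The converse holds because $\sum_g\chi(g)=0$ for non-trivial $\chi$.
\end{proof}

For $p$-groups all of these transforms can be annihilated at once. This is known (see the remark after Theorem 1.2 of \cite{BK}), and we recall the deduction in Section 4.1.

\begin{proposition}\label{vanish}
Let $G$ be a finite $p$-group. There is an $n_0=n_0(G,V,m)$ such that for all $n\geq n_0$, all unit vectors $v\in V$, and all continuous $f:S^{n-1}\rightarrow\mathbb{R}^m$, some $\iota$ satisfies $c_{j,\chi}(\iota)=0$ for all $j$ and all non-trivial $\chi$.
\end{proposition}

\subsection{Averages of Translates}
Fix $p$ and $d$. Let $r\geq\max\{d,2\}$ be a power of $p$, and put $q=r^2$. For an integer $s$, define a probability distribution on $\mathbb{Z}_q$ by
\begin{equation}
\nu_s(t)=\frac1q\left(1+\frac12\cos\frac{2\pi(t-s)}{q}\right).
\end{equation}
Its values lie between $\frac1{2q}$ and $\frac3{2q}$.

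For positive probability distributions $\mu,\nu$ on a finite set, let $D(\mu\|\nu)=\sum\mu\log(\mu/\nu)$ be the relative entropy. Applying $\log x\leq x-1$ to $\sqrt{\nu/\mu}$ and to $\mu/\nu$ gives the standard inequalities
\begin{equation}\label{entropy}
\sum(\sqrt\mu-\sqrt\nu)^2\;\leq\; D(\mu\|\nu)\;\leq\;\sum\frac{(\mu-\nu)^2}{\nu}.
\end{equation}
The construction depends on the gap between the exponents in the two parts of the next lemma.

\begin{lemma}\label{translates}
Let $C=\pi^2d^2+\pi$.

\noindent (a) For any weights $w_1,\ldots,w_d\geq0$ with sum $1$ there is an integer $b$ such that
\[D\Big(\sum_{a=1}^d w_a\nu_{ar}\,\Big\|\,\nu_b\Big)\leq \frac{2C^2}{r^4}.\]

\noindent (b) For distinct $a,a'\in\{1,\ldots,d\}$,
\[\sum_{t\in\mathbb{Z}_q}\sqrt{\nu_{ar}(t)\nu_{a'r}(t)}\leq 1-\frac1{6r^2}.\]
\end{lemma}

\begin{proof}
(a) Let $\bar s=\sum_a w_a\,ar$ and $b=\lfloor\bar s\rfloor$. Fix $t$ and put $\phi(s)=\cos(2\pi(t-s)/q)$ for real $s$. In the Taylor expansion about $\bar s$ the linear terms average to zero, so
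\[\Big|\sum_a w_a\phi(ar)-\phi(\bar s)\Big|\leq\frac12\Big(\frac{2\pi}{q}\Big)^2(dr)^2=\frac{2\pi^2d^2}{r^2}.\]
Also $|\phi(\bar s)-\phi(b)|\leq 2\pi/r^2$. Hence $|\sum_aw_a\nu_{ar}(t)-\nu_b(t)|\leq C/(qr^2)$ for all $t$. The claim follows from the upper bound in (\ref{entropy}) and $\nu_b\geq 1/(2q)$.

(b) The difference $\nu_{ar}-\nu_{a'r}$ has only the frequencies $\pm1$, which are distinct because $q\geq4$. Since $r$ does not divide $a-a'$, Parseval's identity gives
\[\sum_t(\nu_{ar}(t)-\nu_{a'r}(t))^2=\frac1{2q}\sin^2\frac{\pi(a-a')}{r}\geq\frac{2}{qr^2}.\]
As $(\sqrt{\nu_{ar}}+\sqrt{\nu_{a'r}})^2\leq 6/q$, we get $\sum_t(\sqrt{\nu_{ar}}-\sqrt{\nu_{a'r}})^2\geq 1/(3r^2)$. The left side equals $2-2\sum_t\sqrt{\nu_{ar}\nu_{a'r}}$.
\end{proof}

\subsection{Proof of Theorems \ref{knaster} and \ref{orbits}}
Complex function spaces are regarded as real Euclidean spaces, with $\langle\phi,\psi\rangle=\operatorname{Re}\sum\phi\bar\psi$. We write $\zeta_q=\exp(2\pi\sqrt{-1}/q)$.

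\begin{proof}[Proof of Theorem \ref{orbits}(a)]
Keep $r$ and $q=r^2$ as above, and put $\ell=r^3$, $\Omega=\mathbb{Z}_q^\ell$, and $V=\mathbb{C}^\Omega$.

\smallskip
\noindent\textit{The group.} Write $t_{<j}=(t_1,\ldots,t_{j-1})$. Consider the maps $\tau:\Omega\rightarrow\Omega$ of the form
\begin{equation}\label{triangular}
(\tau t)_j=t_j-b_j(t_{<j}),\qquad 1\leq j\leq\ell,
\end{equation}
where the $b_j:\mathbb{Z}_q^{j-1}\rightarrow\mathbb{Z}_q$ are arbitrary functions. Each $\tau$ is a bijection, since $t_1,t_2,\ldots$ can be recovered in turn from $\tau t$, and a composition of two such maps is another. They therefore form a group $T$, the iterated wreath product of $\mathbb{Z}_q$, of order $q^{1+q+\cdots+q^{\ell-1}}$. Let $G$ consist of the operators
\[(g\phi)(t)=\zeta_q^{\kappa(t)}\phi(\tau t),\qquad \tau\in T,\quad \kappa:\Omega\rightarrow\mathbb{Z}_q.\]
This is a group of isometries of $V$ of order $q^{|\Omega|}|T|$, and so a $p$-group. Let $v(t)=\prod_j\sqrt{\nu_0(t_j)}$. For $\tau$ as in (\ref{triangular}) we have $v\circ\tau=\sqrt P$, where $P$ is the probability distribution
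\begin{equation}\label{P}
P(t)=\prod_{j=1}^\ell\nu_{b_j(t_{<j})}(t_j).
\end{equation}

\smallskip
\noindent\textit{The subspace.} For $1\leq a\leq d$ put $Q_a(t)=\prod_j\nu_{ar}(t_j)$ and $\psi_a=\sqrt{Q_a}$. The $\psi_a$ are unit vectors, and Lemma \ref{translates}(b) gives
\begin{equation}\label{orth}
0\leq\langle\psi_a,\psi_{a'}\rangle\leq\Big(1-\frac1{6r^2}\Big)^{r^3}\leq e^{-r/6}\qquad(a\neq a').
\end{equation}
Let $E$ be their real span.

\smallskip
\noindent\textit{The approximation.} Fix a unit vector $u\in\mathbb{R}^d$. Put $\psi=\sum_au_a\psi_a$, and let $Q$ be the probability distribution $\sum_au_a^2Q_a$. Since $(\alpha-\beta)^2\leq|\alpha^2-\beta^2|$ for $\alpha,\beta\geq0$,
\begin{equation}\label{first}
\big\||\psi|-\sqrt Q\big\|^2\leq\sum_t|\psi(t)^2-Q(t)|\leq\sum_{a\neq a'}|u_au_{a'}|\langle\psi_a,\psi_{a'}\rangle\leq d\,e^{-r/6}.
\end{equation}
Under $Q$, the conditional distribution of $t_j$ given $t_{<j}$ is an average of translates:
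\[Q(\,\cdot\mid t_{<j})=\sum_aw_a(t_{<j})\,\nu_{ar},\]
where the weights $w_a(t_{<j})$ are proportional to $u_a^2\prod_{i<j}\nu_{ar}(t_i)$. Let $b_j(t_{<j})$ be the integer which Lemma \ref{translates}(a) assigns to these weights. (This choice is a discrete form of F\"ollmer's drift \cite{Follmer}.) Define $\tau$ and $P$ by (\ref{triangular}) and (\ref{P}). Writing $Q$ as the product of its conditional distributions, we obtain
\[D(Q\|P)=\sum_{j=1}^\ell\sum_{t\in\Omega}Q(t)\,D\big(Q(\,\cdot\mid t_{<j})\,\big\|\,\nu_{b_j(t_{<j})}\big)\leq\frac{2C^2\ell}{r^4}.\]
By (\ref{entropy}), therefore,
\begin{equation}\label{second}
\|\sqrt Q-\sqrt P\|^2\leq 2C^2/r.
\end{equation}
It remains to restore the signs. Let $\kappa(t)=0$ where $\psi(t)\geq0$, and $\kappa(t)=\lfloor q/2\rfloor$ elsewhere. Note that $|\zeta_q^{\lfloor q/2\rfloor}+1|\leq\pi/q$. The element $g\in G$ given by $\tau$ and $\kappa$ has $gv=\zeta_q^\kappa\sqrt P$, so (\ref{first}) and (\ref{second}) yield
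\[\|gv-\psi\|\leq\frac\pi q+\big\|\sqrt P-|\psi|\big\|\leq\frac{\pi}{r^2}+C\sqrt{\frac2r}+\sqrt d\,e^{-r/12}.\]
This tends to zero as $r\rightarrow\infty$, uniformly in $u$. By (\ref{orth}) the Gram matrix of the $\psi_a$ tends to the identity. For large $r$, then, $\dim E=d$ and every unit vector of $E$ is within $\varepsilon/2$ of $\sum_a u_a\psi_a$ for some unit vector $u$. This proves (a).
\end{proof}

To pass from approximate to exact copies, we absorb the error in an almost orthonormal summand. This device is due to Frankl and R\"odl \cite{FR90} and is also used in \cite{BK}. Here the summand is obtained by prescribing Fourier coefficients.

\begin{proof}[Proof of Theorem \ref{orbits}(b)]
We may assume $\lambda<1$. Take $G,V,v,E$ from part (a), with $d=k$ and $\varepsilon=\lambda/(2k^2)$. Let $A=\mathbb{Z}_{p^2}^k$, and let its character group $\hat A$ act on $\mathbb{C}^A$ by pointwise multiplication. We show that the $p$-group $G\times\hat A$, acting on $V\oplus\mathbb{C}^A$, has the required property.

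Let $\Gamma$ be the Gram matrix of $X$. The matrix $(\Gamma-\lambda I)/(1-\lambda)$ is positive semidefinite with unit diagonal, so it is the Gram matrix of unit vectors $u_1,\ldots,u_k\in E$. Choose $g_i\in G$ with $\|g_iv-u_i\|\leq\varepsilon$, and for $i\neq j$ put
\[\eta_{ij}=\frac{\Gamma_{ij}-(1-\lambda)\langle g_iv,g_jv\rangle}{\lambda}.\]
Then $\eta_{ij}=\eta_{ji}$. Since $\Gamma_{ij}=(1-\lambda)\langle u_i,u_j\rangle$, we have $|\eta_{ij}|\leq2\varepsilon/\lambda=1/k^2$. Let $\chi_i(s)=\zeta_{p^2}^{s_i}$ be the coordinate characters of $A$, and define
\[\mu=\frac1{|A|}\Big(1+\sum_{i\neq j}\eta_{ij}\,\chi_i\bar\chi_j\Big).\]
This function is real and positive. Because $p^2>2$, the characters $\chi_i\bar\chi_j$ with $i\neq j$ are non-trivial and pairwise distinct. Orthogonality of characters shows that $w=\sqrt\mu$ is a unit vector and that $\langle\chi_iw,\chi_jw\rangle=\eta_{ij}$ for $i\neq j$. The unit vectors
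\[y_i=\big(\sqrt{1-\lambda}\;g_iv,\ \sqrt\lambda\;\chi_iw\big),\qquad 1\leq i\leq k,\]
thus have Gram matrix $\Gamma$, and all lie in the orbit of $(\sqrt{1-\lambda}\,v,\sqrt\lambda\,w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knaster}]
Apply Theorem \ref{orbits}(b) with $p=2$, and multiply the group by a factor $\mathbb{Z}_2$ acting as $\pm I$. This gives a $2$-group $G$ and a representation $V$, depending only on $k$ and $\lambda$, in which some orbit $Gv$ contains $\pm y_1,\ldots,\pm y_k$ for a copy $\{y_i\}$ of $X$. Let $n\geq\max\{n_0(G,V,m),k+1\}$. By Proposition \ref{vanish} and Lemma \ref{fourier}, $f$ is constant on $\iota(Gv)$ for some $\iota$. The vectors $\iota(y_i)$ and $x_i$ have the same Gram matrix, so some $\rho\in O(n)$ carries each $x_i$ to $\iota(y_i)$. As $n>k$, we may take $\det\rho=1$.
\end{proof}

\section{Topological Ingredients}

\subsection{Frames and the Equivariant Test Map}
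For the abelian groups of \cite{Simon}, the obstruction is a top Chern or Stiefel--Whitney class. For general $p$-groups one works instead in equivariant stable cohomotopy, where the required non-vanishing comes from Carlsson's proof \cite{Carlsson} of the Segal conjecture. We use the following consequence, stated in this form in \cite[Lemma 1]{DK}; see also \cite{Bartsch, CM}.

\begin{theorem}[Borsuk--Ulam for $p$-groups]\label{BU}
Let $G$ be a finite $p$-group and $U$ a finite-dimensional real representation with $U^G=0$. There is an $s=s(G,U)$ such that every equivariant map from an $(s-1)$-connected free $G$-space to $U$ has a zero.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{vanish}]
After adding the regular representation to $V$, we may assume that $V$ is faithful. The configuration space is the Stiefel manifold $Y$ of linear isometric embeddings $\iota:V\rightarrow\mathbb{R}^n$. It is $(n-\dim V-1)$-connected, and $G$ acts freely on it by $h\cdot\iota=\iota\circ h^{-1}$.

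Let $U$ be the direct sum, over $1\leq j\leq m$ and the non-trivial irreducible $\chi$, of the spaces of complex $d_\chi\times d_\chi$ matrices, with the action $h\cdot c=c\,\chi(h)^{-1}$. Averaging over $G$ shows that $U^G=0$. Substituting $hg$ for $g$ in (\ref{transform}) gives
\[c_{j,\chi}(h\cdot\iota)=c_{j,\chi}(\iota)\,\chi(h)^{-1}.\]
The transforms therefore define a continuous equivariant map $Y\rightarrow U$. By Theorem \ref{BU} it has a zero once $n\geq\dim V+s(G,U)$, and this bound involves neither $v$ nor $f$.
\end{proof}

\subsection{Dimension Estimates}
The proof of Theorem \ref{bound} uses two published results. The first is Gromov's overlap theorem \cite{Gromov} (see also \cite{MW}).

\begin{theorem}[Gromov]\label{overlap}
Fix $m$. For any continuous map from the $m$-skeleton of the simplex on $N$ vertices to $\mathbb{R}^m$, some point lies in the images of at least $\big(\frac1{(m+1)!}-o(1)\big)\binom N{m+1}$ of the $m$-faces, where $o(1)\rightarrow0$ as $N\rightarrow\infty$.
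\end{theorem}

The second is the theorem of Frankl and R\"odl \cite{FR04} that every simplex is $\alpha$-hyper Ramsey for every $\alpha>0$. We state it for spheres of radius $1$.

\begin{theorem}[Frankl--R\"odl]\label{FR}
Let $X'$ be a linearly independent finite set of unit vectors. There are $\sigma>0$ and $C_0>1$ such that, for all sufficiently large $L$, there is a non-empty set $H\subset S^{L-1}$ with $|H|\leq C_0^L$ in which every subset of density at least $e^{-\sigma L}$ contains a copy of $X'$.
\end{theorem}

We need a version for pairs, which follows from the usual product argument of \cite{FR90}.

\begin{lemma}\label{pairs}
Let $\Gamma'$ be a positive definite $k\times k$ matrix with unit diagonal. For every $s\geq1$ there exist $L=O_{\Gamma'}(s)$ and non-empty finite sets $H,H'\subset S^{L-1}$ with the following property. Every subset of $H\times H'$ of density at least $e^{-s}$ contains pairs $(u_1,u_1'),\ldots,(u_k,u_k')$ such that the $u_i$ have Gram matrix $\Gamma'$ and the $u_i'$ are orthonormal.
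\end{lemma}

\begin{proof}
Put $\delta=e^{-s}/2$. By Theorem \ref{FR}, in some dimension $L'=O(s)$ there is a set $H'$ of size $e^{O(s)}$ whose subsets of density at least $\delta$ contain orthonormal $k$-tuples. By the same theorem, in some dimension $L=O(s)$ with $L\geq L'$ there is a set $H$ whose subsets of density at least $\delta/|H'|^k$ contain $k$-tuples with Gram matrix $\Gamma'$.

Let $S\subset H\times H'$ have density at least $2\delta$. For at least $\delta|H|$ points $u\in H$, the slice $\{u'\mid(u,u')\in S\}$ has density at least $\delta$, and so contains an orthonormal $k$-tuple. One such tuple occurs for at least $\delta|H|/|H'|^k$ points $u$. Choose the $u_i$ among these.
\end{proof}

The plan is to map a large simplex to the sphere so that, on each piece of each $m$-face, only a small part of the vector moves. One fiber of $f$ meets many pieces. Among these we find $k$ whose moving parts are mutually orthogonal, so that the inner products do not depend on where the fiber meets them.

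\begin{proof}[Proof of Theorem \ref{bound}]
Let $\Gamma$ be the Gram matrix of $X$, and fix an integer $K>1/\lambda(X)$. Then
\[\Gamma'=\frac{\Gamma-K^{-1}I}{1-K^{-1}}\]
is positive definite with unit diagonal. Put $M=Km$ and $s=\log\big((m+1)!\,(2m+2)^M\big)$, and take $L,H,H'$ from Lemma \ref{pairs}. Let
\[\mathbb{R}^n=(\mathbb{R}^L\otimes\mathbb{R}^{m+1})\oplus(\mathbb{R}^L)^M,\]
with vectors written as $x=(x_0,x_1,\ldots,x_M)$. Since $s=O_X(m\log2m)$, we have $n=(m+1+M)L=O_X(m^2\log 2m)$. Let $f:S^{n-1}\rightarrow\mathbb{R}^m$ be continuous.

\smallskip
\noindent\textit{Step 1: Curved simplices.} Let $\Theta=S^{(m+1)L-1}\times(S^{L-1})^M$, with its uniform probability measure $\theta$. Consider a tuple $\omega=(\omega^0,\ldots,\omega^m)\in\Theta^{m+1}$, where $\omega^a=(z^a,v^a_1,\ldots,v^a_M)$. Call it \textit{generic} if $z^0,\ldots,z^m$ are linearly independent. Almost every tuple is generic.

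For $t=(t_0,\ldots,t_m)$ in the standard simplex $\Delta^m$, divide $[0,M]$ into consecutive intervals $I_0,\ldots,I_m$ of lengths $Mt_0,\ldots,Mt_m$. Let $w_{ab}$ be the length of $I_a\cap[b-1,b]$. For generic $\omega$ define $x^\omega(t)=(x_0,\ldots,x_M)$ by
\begin{align*}
x_b&=\frac1{\sqrt M}\sum_{a=0}^m\max\{2w_{ab}-1,0\}\,v_b^a\qquad(1\leq b\leq M),\\
x_0&=\Big(1-\sum_{b=1}^M\|x_b\|^2\Big)^{1/2}\frac{\sum_at_az^a}{\|\sum_at_az^a\|}.
\end{align*}
At most one term in the sum for $x_b$ is non-zero, so $\|x_b\|^2\leq1/M$ and $x^\omega(t)\in S^{n-1}$. This point depends continuously on $(\omega,t)$. It is determined by the ordered list of those pairs $(\omega^a,t_a)$ with $t_a>0$.

\smallskip
\noindent\textit{Step 2: A fiber meeting many simplices.} We claim that for some $c\in\mathbb{R}^m$,
\begin{equation}\label{heavy}
\theta^{m+1}\big(\{\omega\text{ generic}\mid c\in f(x^\omega(\Delta^m))\}\big)\geq\frac1{(m+1)!}.
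\end{equation}
Choose a $\theta$-equidistributed sequence in $\Theta$ any $m+1$ terms of which are generic. An independent random sequence has both properties almost surely. Label the vertices of a simplex by the first $N$ terms. The maps $x^\omega$, for the increasing $(m+1)$-tuples $\omega$ of these terms, agree on common faces. They thus define a continuous map from the $m$-skeleton to $S^{n-1}$. Let $c_N$ be the point given by Theorem \ref{overlap} for its composition with $f$. Since $f$ is bounded, $c_N$ converges to some $c$ along a subsequence.

The uniform measure $\theta_N$ on these increasing tuples converges weakly to $\theta^{m+1}$. Indeed, cut $\{1,\ldots,N\}$ into a large fixed number of nearly equal intervals. The terms in each interval become equidistributed, and all but a small proportion of the tuples have their indices in distinct intervals. Now the set of pairs $(c',\omega)$ such that $\omega$ is not generic or $c'\in f(x^\omega(\Delta^m))$ is closed. Its measure under $\delta_{c_N}\times\theta_N$ is at least $1/(m+1)!-o(1)$. The portmanteau theorem gives (\ref{heavy}).

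\smallskip
\noindent\textit{Step 3: Fixing the moving coordinates.} Let $\Xi=\Gr_{m+1}(\mathbb{R}^L\otimes\mathbb{R}^{m+1})\times(S^{L-1})^M$, with its uniform probability measure. For an $m$-element set $B\subset\{1,\ldots,M\}$, let $Z_B$ be the closed set of all $(W,v_1,\ldots,v_M)\in\Xi$ for which some $x\in f^{-1}(c)$ satisfies
\begin{equation}\label{piece}
x_0\in W,\qquad x_b\in\mathbb{R}v_b\quad(b\in B),\qquad x_b=\frac{v_b}{\sqrt M}\quad(b\in\{1,\ldots,M\}\setminus B).
\end{equation}
For any $t$, at most $m$ of the intervals $[b-1,b]$ have an endpoint of some $I_a$ in their interior, and each of the others lies in a single $I_a$. So if $f(x^\omega(t))=c$, then there are an $m$-set $B$ and a function $a:\{1,\ldots,M\}\rightarrow\{0,\ldots,m\}$ with
\[\big(\Span(z^0,\ldots,z^m),\,v_1^{a(1)},\ldots,v_M^{a(M)}\big)\in Z_B.\]
For each fixed function $a$, the left side is uniformly distributed in $\Xi$ when $\omega$ has law $\theta^{m+1}$. There are at most $2^M(m+1)^M$ pairs $(B,a)$. By (\ref{heavy}), some $Z_B$ therefore has measure at least $e^{-s}$. Fix this $B$.

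\smallskip
\noindent\textit{Step 4: The copy of $X$.} Choose independent Haar-random orthogonal maps $R_0$ of $\mathbb{R}^L\otimes\mathbb{R}^{m+1}$ and $R_1,\ldots,R_M$ of $\mathbb{R}^L$. Assign to $(u,u')\in H\times H'$ the point of $\Xi$ given by
\[W=R_0(u'\otimes\mathbb{R}^{m+1}),\qquad v_b=R_bu'\quad(b\in B),\qquad v_b=R_bu\quad(b\notin B).\]
For each fixed pair this point is uniformly distributed. Hence, for some choice of $R_0,\ldots,R_M$, the pairs sent into $Z_B$ have density at least $e^{-s}$. Take $(u_i,u_i')$ among them as in Lemma \ref{pairs}, and let $x^{(i)}\in f^{-1}(c)$ be corresponding unit vectors satisfying (\ref{piece}).

Let $i\neq j$. Since $u_i'\perp u_j'$, the component $0$ and the components $b\in B$ contribute nothing to $\langle x^{(i)},x^{(j)}\rangle$. Each of the other $M-m$ components contributes $\Gamma'_{ij}/M$. Thus
\[\langle x^{(i)},x^{(j)}\rangle=(1-K^{-1})\Gamma'_{ij}=\Gamma_{ij},\]
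and $f$ takes the value $c$ on a copy of $X$.
\end{proof}

\subsection{Concluding Remarks}
The orbit method reaches some linearly dependent sets besides $X\cup-X$. Suppose that $X_1,\ldots,X_h$ are linearly independent sets of unit vectors in mutually orthogonal subspaces, and that $a_1^2+\cdots+a_h^2=1$. Taking the direct product of the groups in the proof of Theorem \ref{knaster} answers Problem 1 affirmatively for the set of all sums $\pm a_1x_1\pm\cdots\pm a_hx_h$ with $x_i\in X_i$.

Independence cannot simply be dropped from Theorem \ref{orbits}(b), since almost every triple on a great circle lies in no orbit of any finite group on a unit sphere \cite[Theorem 1.5 and its proof]{BK}. We do not settle Problem 1 for general dependent sets. Our dimensions also depend on $\lambda(X)$, so Theorem \ref{knaster} does not give the bound in $k$ and $m$ alone that the weak Knaster conjecture asks for. Finally, $n(X,m)$ is linear in $m$ for linearly independent triples \cite[Corollary 4.2]{BK}. We do not know whether the bound of Theorem \ref{bound} can be made linear for every linearly independent $X$.

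\end{document}
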